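\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist{topsep=3pt,itemsep=2pt,partopsep=0pt}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bB}{\mathbf B}
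\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Pl}{\mathrm{Pl}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}
\title[Nonvanishing in positive characteristic]{Nonvanishing for varieties with nef canonical or anticanonical divisor in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety, of any dimension, over an algebraically closed field of characteristic $p>0$. We prove that a nef divisor $L$ with $L-K_X$ nef is numerically equivalent to an effective $\Q$-divisor. If $-K_X$ is nef, we deduce that $H^0(X,-mK_X)\neq0$ for some $m>0$. If $K_X$ is nef, then it is numerically effective, and over $\overline{\mathbb F}_p$ the variety carries a nonzero pluricanonical form.
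\end{abstract}

\maketitle

\section{Introduction}

We fix an algebraically closed ground field $k$ of characteristic $p>0$.

A basic problem about a variety with nef canonical or anticanonical divisor is to find a section of some multiple of that divisor. For a smooth complex projective variety $X$, the following is known:
\begin{itemize}
\item[(i)] if $K_X$ is nef, then it is semiample \cite{Ope26a} (see also \cite{HJL26}); more generally, if $K_X$ is pseudo-effective and both $L$ and $L-K_X$ are nef, then $L$ is numerically semiample \cite{Ope26b};
\item[(ii)] if $-K_X$ is nef, then $\kappa(X,-K_X)\ge0$ when $\dim X\le3$ \cite{LMP22,Mul23}, and also when $-K_X$ has a smooth semipositive metric \cite{Ope26c}.
\end{itemize}

These proofs use the minimal model program, vanishing theorems or analytic methods. In characteristic $p$ there is the further difficulty that a variety with nef canonical divisor can be uniruled. The closest earlier results are the following.
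\begin{itemize}
\item For threefolds, nonvanishing was proved by Xu and Zhang when $p>5$ \cite{XZ19}, and abundance by Bernasconi, Witaszek and Xu when $p>42$ \cite{BWX26}.
\item If $-K_X$ is nef, the Albanese morphism is surjective by Ejiri and Patakfalvi \cite{EP23}. Building on \cite{Eji23}, Fan and Zhang showed that it becomes locally trivial after an isogeny \cite[Theorem~1.2]{FZ26}.
\item If $-K_X$ is numerically semiample, then it is semiample \cite[Theorem~1.1]{FZ26}. In particular, a numerically trivial canonical divisor is torsion.
\end{itemize}

The last result starts from a divisor already known to be numerically effective. It leaves open the next two questions, the first of which is the smooth case of the numerical nonvanishing problem of \cite{HL20,LP20}.

\begin{ques}
Let $L$ be a nef divisor on a smooth projective variety $X$ over $k$, with $L-K_X$ nef. Is $L$ numerically effective?
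\end{ques}

\begin{ques}
If $-K_X$ is nef, is $\kappa(X,-K_X)\ge0$?
\end{ques}

We show that both answers are positive, in every dimension and for every $p$.

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective variety over $k$, and let $L$ be a $\Q$-divisor such that $L$ and $L-K_X$ are nef.

Then $L$ is numerically equivalent to an effective $\Q$-divisor. The same holds for every $\Q$-divisor $D$ such that $D-\eta L$ and $L-\eta D$ are pseudo-effective for some $\eta>0$.
\end{thm}

For the anticanonical divisor, the second assertion combines with the work of Fan and Zhang to give an actual section.

\begin{thm}\label{thm:anti}
Let $X$ be a smooth projective variety over $k$ with $-K_X$ nef. Then $H^0(X,-mK_X)\ne0$ for some $m>0$.
\end{thm}

We record two more consequences.

\begin{cor}\label{cor:min}
Let $X$ be a smooth projective variety over $k$.
\begin{enumerate}
\item If $K_X$ is nef, then it is numerically equivalent to an effective $\Q$-divisor. If moreover $k=\overline{\mathbb F}_p$ or $\Alb(X)=0$, then $\kappa(X)\ge0$.
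\item If $-K_X$ is nef, for instance if $K_X\equiv0$, then every nef divisor on $X$ is numerically equivalent to an effective $\Q$-divisor.
\end{enumerate}
\end{cor}

\textbf{Strategy of the proof}.
We prove that every extremal ray of a suitable cone of classes dominated by $L$ is a limit of effective classes in that cone. There are three steps.

First, we show that the cotangent bundle of the base of the nef reduction of $L$ is numerically flat along all movable curve classes on which $L$ vanishes (Theorem~\ref{thm:flat}). This replaces the canonical bundle formula. The use of trace maps here follows \cite{EP23,Eji23,FZ26}.

Second, flatness bounds the degrees of the higher Gauss maps of certain polarizations. We show that such a bound yields, in characteristic $p$, a form of the differentiation lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL95}, and a separable fibration whenever there is a gap between successive minima in the sense of Ambro and Ito \cite{AI20} (Proposition~\ref{prop:gap}). This reduces the problem to a fiber $V$ on which there is no gap.

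Third, we approximate a multiple of the extremal class by a line bundle and study multiplicities on $\Gm$-torsors over powers of $V$. The idea of comparing the diagonal with a general point on such a torsor over $V\times V$ is due to OpenAI \cite{Ope26a}; see also \cite{HJL26}. Those papers rely on good minimal models in lower dimension. We instead iterate the comparison (Proposition~\ref{prop:double}) and find the required divisor by a local estimate for Wronskians (Proposition~\ref{prop:key}).

\begin{examp}
Blow up $\mathbb P^2$ at nine points of a smooth cubic, chosen so that the strict transform of the cubic has non-torsion normal bundle. Then $-K_X$ is nef of numerical dimension one and $\kappa(X,-K_X)=0$. So the divisor in Theorem~\ref{thm:anti} need not move. A non-torsion line bundle of degree zero on an elliptic curve shows that numerical equivalence is needed in Theorem~\ref{thm:main}.
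\end{examp}

\subsection{Further remarks and questions.}
We do not prove abundance, and the following questions also remain.

\begin{ques}
(1) Does $\kappa(X)\ge0$ hold in Corollary~\ref{cor:min}(1) over every $k$?

(2) Is a pseudo-effective canonical divisor numerically effective?
\end{ques}

\begin{rmk}
Part (1) holds when $K_X\equiv0$ by \cite{FZ26}. Our method does not reach (2), because it repeatedly uses an \emph{integral} movable curve class orthogonal to $L$, obtained from the powers of $L$.
\end{rmk}

\section{Notation and conventions}

\begin{itemize}
\item Our results can be checked after enlarging $k$, so we take $k$ uncountable. The conventions below also apply over algebraically closed extensions of $k$. We write $\Fr$ for the absolute Frobenius and, unless stated otherwise, $A$ for a very ample divisor on the variety at hand.

\item A \emph{model} of a function field $F$ is a normal projective variety with function field $F$. Every model is dominated by a $\Q$-factorial one. Indeed, it has a purely inseparable alteration by a finite quotient of a smooth variety \cite[Corollary~5.15]{dJ97}, and we may normalize a Frobenius twist of that quotient in $F$. A point over an extension field is \emph{generic} if it lies over the generic point, and a curve is \emph{generic} if it contains such a point.

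\item A \emph{fibration} is an inclusion $F_0\subset F$ with $F_0$ algebraically closed in $F$, or a corresponding map of models $Y\dashrightarrow T$. Its \emph{fiber} is the normalization of the reduced geometric generic fiber of the graph. We call $T$ \emph{adapted} to $Y$ if no prime divisor of $Y$ has image of codimension $\ge2$. All sufficiently high models $T$ are adapted.

\item A \emph{divisor of $F$} is an $\R$-Cartier divisor on some model, identified with its pullbacks. Its \emph{trace} on a model is its pushforward. Nef divisors have rational coefficients. We write $D\preceq D'$ if $D'-D$ is pseudo-effective, and say that $D'$ \emph{dominates} $D$ if $D\preceq cD'$ for some $c>0$. A class is \emph{movable} if it is a limit of multiples of linear systems without fixed components. On a $\Q$-factorial model, every pseudo-effective class is movable plus effective (push forward the divisorial Zariski decomposition from a smooth alteration).

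\item For a finite-dimensional subspace $0\ne U\subset F$, let $[U]$ be the free divisor of $F$ generated by $U$. For $B$ nef and $Q$ nef and big, in dimension $n$, Siu's inequality \cite[Theorem~2.2.15]{Laz04} reads
\begin{equation}\label{eq:siu}
B\preceq n\,\frac{B\cdot Q^{n-1}}{Q^n}\,Q .
\end{equation}

\item Let $f$ be a fibration of relative dimension $d$. An \emph{average} is a map
\[
\phi(D)=f_*(D\cdot N_1\cdots N_d)/f_*(N_1\cdots N_d)
\]
from divisor classes of $F$ to those of $F_0$, where the $N_i$ are nef and the denominator is positive. It is computed as a Deligne pairing on a flattening. Averages preserve nefness and pseudo-effectivity, fix the divisors of $F_0$, and are stable under composition and under passage to the fiber over a subfield of $F_0$.

\item A nef divisor has \emph{maximal nef dimension} if it is positive on all generic curves. The \emph{nef reduction} of a nef divisor is a fibration, proper over the generic point of the base, that contracts exactly the generic curves of degree zero \cite[Theorem~2.9]{CTX15}.

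\item For a big divisor $Q$, let $\tau(Q)$ be the supremum of $\mult_xD$ over effective $D\sim_\R Q$, where $x$ is a geometric generic point and $D$ is defined over the field of $x$. If $Q$ is nef, let $\eps(Q)$ be its Seshadri constant at $x$. For a subvariety $\Sigma\ni x$,
\begin{equation}\label{eq:sesh}
\eps(Q)^{\dim\Sigma}\le Q^{\dim\Sigma}\cdot\Sigma,\qquad
\eps(Q)^{n-1}\tau(Q)\le Q^n\le\tau(Q)^n .
\end{equation}

\item A \emph{degree} on a model $Z$ is a homomorphism $\deg\colon\mathrm{Cl}(Z)\to\R$ that is nonnegative on effective divisors. A \emph{bundle} is a torsion-free sheaf on an open subset of some $Z^{1/p^e}$ meeting all prime divisors of positive degree. Bundles are adelic vector bundles over the perfect closure of $k(Z)$. They have Harder--Narasimhan filtrations over that field \cite{CM20}, and their extreme slopes $\mu^+,\mu^-$ are additive under tensor products (see the appendix of \cite{CM22}; the argument goes back to \cite{RR84}). A bundle is \emph{$\deg$-flat} if $\mu^+=\mu^-=0$. Such bundles are closed under duals, tensor products, extensions, kernels and cokernels modulo torsion.

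\item Let $F_0\subset F$ be a separable fibration, and $\partial^\alpha$ the Hasse derivatives for a separating transcendence basis. If $z$ are \'etale coordinates over $k$ at the generic point of a prime divisor $G$, the inverse function theorem gives Eisenstein's estimate
\begin{equation}\label{eq:eis}
\partial^\alpha=\sum_{|\beta|\le|\alpha|}c_{\alpha\beta}\partial_z^\beta,\qquad \ord_Gc_{\alpha\beta}\ge-c_G|\alpha| .
\end{equation}
Complete the basis by one of $F_0/k$. If all these functions are regular along $G$, one can take for $c_G$ twice the order of their Jacobian. So $c_G=0$ for almost all $G$.

For $u_1,\dots,u_\rho\in F$ independent over $F_0$, put $\Wr=\det(\partial^{\alpha_i}u_j)\neq0$, where the $\alpha_i$ are the initial exponents, in degree-lexicographic order, of the $F$-span of their Taylor series. Multiplying the $u_j$ by $g$ multiplies $\Wr$ by $g^\rho$. If the $u_j$ are sections of $Q$ on the fiber, then $|\alpha_i|\le\tau(Q)$.
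\end{itemize}

\section{Numerical flatness of cotangent bundles}

\subsection{Lemmas on fibrations}

\begin{lem}\label{lem:sep}
A fibration $F_0\subset F$ is separable if the kernel of $\Omega_{F_0}\otimes F\to\Omega_F$ is defined over $F_0$.
\end{lem}

\begin{proof}
Choose $x_1,\dots,x_s\in F_0$ whose differentials form a basis of the image, and extend them to a $p$-basis of $F$. The dual derivations $\partial_1,\dots,\partial_s$ preserve $F_0$, and the others kill it. So their field of constants in $F_0$ has index $p^s$. This field is $F_0\cap F^p=F_0^p$, hence $s=\operatorname{trdeg}F_0$.
\end{proof}

\begin{lem}\label{lem:descent}
Let $f\colon Y\dashrightarrow T$ be a fibration of $\Q$-factorial models, with $T$ adapted to $Y$, and let $Y'\to Y$ be a $\Q$-factorial model on which $f$ is a morphism. Let $D$ be a movable class on $Y'$, numerically trivial on the fiber, and let $B$ be the trace on $T$ of an average of $D$.

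Then $D$ and $f^*B$ have the same trace in $N^1(Y)$. In particular, a nef divisor is numerically equivalent to any average on its nef reduction, and this average has maximal nef dimension.
\end{lem}

\begin{proof}
We may assume that the relative dimension $d$ is positive. Let $\Gamma\subset Y$ be a generic complete intersection curve. Its image in $T$ meets only points of codimension $\le1$. Thus $S=(Y'\times_T\Gamma)_{\rm red}$ is irreducible. Let $V$ be the pullback to $S$ of a point of $\Gamma$. As $f_*(D^2A^{d-1})$ is pseudo-effective, we have $(D-cV)^2A^{d-1}\ge0$ on $S$ for all $c$. If $(D-cV)A^d=0$, the Hodge index theorem gives $D\equiv cV$ on $S$. Hence $D\cdot\Gamma=c=f^*B\cdot\Gamma$, and such curves span $N_1(Y)$. For the last assertion, take $Y$ and $T$ so high that the nef divisor and its average are defined on them.
\end{proof}

For a separable fibration $f\colon Y\dashrightarrow T$ with fiber $V$ of dimension $d$, and $Q$ nef and big, set
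\[
Q_T=\frac{f_*(Q^{d+1})}{(d+1)\,Q^d\cdot V}.
\]
Suppose $M$ is nef, of numerical dimension $\nu$ on $V$, and let $\phi_M$ be the average given by $M^\nu A^{d-\nu}$. Expanding the powers, we find $c>0$ such that
\begin{equation}\label{eq:limit}
(M+\eta A)_T-c\,\phi_M(M)\ \text{ is nef for all small }\eta>0 .
\end{equation}

\begin{lem}\label{lem:wr}
Let $T$ be adapted to $Y$. Let $\Omega_f$ be $\Omega_Y/f^*\Omega_T$ modulo torsion, and let $R\sim K_Y-f^*K_T-\det\Omega_f$ be the effective divisor defined by the torsion. Take a degree on a model $Z$ dominating $Y$ rationally, such that prime divisors of positive degree have images of codimension $\le1$ in $Y$. Then
\[
\deg Q_T\le\deg Q+\tau(Q|_V)\max\{0,\mu^+(\Omega_f(2R))\}.
\]
\end{lem}

\begin{proof}
By continuity and homogeneity, assume $Q=[U]$. Let $\rho$ be the dimension of $k(T)U^l$ over $k(T)$. The relative jets of order $\le l\tau(Q|_V)$ of the elements of $U^l$ span a bundle $\cJ$ of rank $\rho$. Apply \eqref{eq:eis} at each prime divisor, with coordinates whose differentials form a basis of $\Omega_f$. It shows that the graded pieces of $\cJ$ embed in $\operatorname{Sym}^i(\Omega_f(2R))\otimes\cO(lQ)$. So $\deg\cJ/l\rho$ is at most the right-hand side.

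The sections of $\det\cJ$ coming from $\bigwedge^\rho U^l$ are proportional to the Pl\"ucker coordinates of the quotient $k(T)U^l$ of $k(T)\otimes U^l$. By the Knudsen--Mumford expansion \cite{KM76}, the divisor generated by these coordinates, divided by $l\rho$, tends to $Q_T$.
\end{proof}

\subsection{Auxiliary positivity}

\begin{lem}\label{lem:growth}
If $M$ is nef of maximal nef dimension on a model $Y$, then $\eps(rM+A)\to\infty$ as $r\to\infty$.
\end{lem}

\begin{proof}
We may assume $n=\dim Y\ge2$. Let $y$ be a geometric generic point. Blow up its reduced preimage in a smooth alteration of $Y$. Let $G$ be the exceptional divisor and $H$ a very ample divisor on the blow-up. Fix an integer $t>0$, and put $P_r=rM+(2-1/r)H$ and $D_r=P_r-tG$. Since $M$ is trivial near $G$, the difference $P_r^n-\operatorname{vol}(D_r)$ is bounded. So $D_r$ is big for large $r$. As $D_{r+1}-D_r$ is ample, the asymptotic test ideals of the $D_r$ increase to an ideal $\mathfrak t$.

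Let $\Gamma\not\subset G$ be a curve meeting $G$, so that $M\cdot\Gamma>0$. Suppose $\mathfrak t\subset I_\Gamma$. By subadditivity, the base ideal of $|lD_r|$ lies in $I_\Gamma^l$. Blow up $\Gamma$, with exceptional divisor $G'$, and choose $0<\delta<1$ with $H-\delta G'$ ample. Then
\[
P_r^n-\operatorname{vol}(D_r)\ge P_r^n-(P_r-\delta G')^n\ge\delta r\,G'\cdot M\cdot(H-\delta G')^{n-2},
\]
which is unbounded. So $\mathfrak t\not\subset I_\Gamma$. By \cite[Theorem~A]{Mus13}, the sheaf $\mathfrak t\otimes\cO(K+rM+(n+3)H-tG)$ is globally generated for large $r$. Hence $tG\cdot\Gamma\le(rM+CA+CG)\cdot\Gamma$, with $C$ independent of $t$ and $\Gamma$. This proves the lemma.
\end{proof}

From now on $X$ and $L$ are as in Theorem~\ref{thm:main}; we may take $L$ Cartier. Call $\gamma\in N_1(X)_\R$ \emph{admissible} if it is nonnegative on effective divisors and $L\cdot\gamma=0$. It defines a degree on $X$. For a fibration $F\subset k(X)$, sheaves on the smooth locus of an adapted model $Y$ pull back to bundles on $X$. We write $\Omega_F$ for the pullback of $\Omega_Y$; it does not depend on $Y$.

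\begin{prop}\label{prop:frob}
Suppose that $F$ has a nef divisor $M$ of maximal nef dimension dominated by $L$, and let $\gamma$ be admissible. For $q=p^e$ and a torsion-free sheaf $\cG$ on $Y$, put $\cA_q(\cG)=\Fr^{e*}\Fr^e_*\cG$.
\begin{enumerate}
\item We have $\mu^-(\cA_q(\cG))\ge\mu^-(\cG)-o(q)$, uniformly in $\cG$.
\item If $\deg\Omega_F\le0$, then $\Omega_F$ is $\gamma$-flat.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $n=\dim Y$, and let $I$ be the ideal of the diagonal. Then $\cA_q(\cG)$ is the restriction of $p_2^*\cG$ to $V(I^{[q]})$. We may take $M$ Cartier on $Y$; it has degree zero. By Lemma~\ref{lem:growth} and Fujita vanishing on the blow-up of a geometric generic point, there is a fixed ample $A_1$ such that $H=rM+A_1$ separates jets of any given order there once $r$ is large.

Fix $s$. The kernel of the map from $H^0(H)\otimes\cO_X$ to jets modulo $I^s$ has degree $\ge-c(s)$, independently of $r$, and its slopes are $\le0$. So its Harder--Narasimhan part $\mathcal N$ of slopes $\ge-1$ has corank $\le c(s)$. Let $\mathfrak a$ be the ideal generated by $\mathcal N$ in the completed local ring at the generic point. Its colength modulo $I^{s'}$ is bounded in terms of $s$ whenever $H$ separates $s'$-jets. For large $r$, Nakayama's lemma therefore gives $I^{s''}\subset\mathfrak a\subset I^s$ for some $s''$.

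Filter $\cA_q(\cG)$ by the ideals $\mathfrak a^jI^i+\mathfrak a^{j+1}$, with $i<s''$ and $j\le nq/s$. The graded pieces are generically quotients of $\mathcal N(-H)^{\otimes j}\otimes\Omega_F^{\otimes i}\otimes\cG$. Hence
\[
\mu^-(\cA_q(\cG))\ge\mu^-(\cG)-\tfrac{nq}{s}(1+\deg A_1)-s''|\mu^-(\Omega_F)| ,
\]
and $s$ was arbitrary.

(2) The algebra $\cA_q=\cA_q(\cO)$ has rank $q^n$ and slope $\frac{q-1}2\deg\Omega_F$. By (1), $\deg\Omega_F=0$. Suppose that $0\neq\mathcal H\subset\cA_p$ has $\mu^-(\mathcal H)>0$. The $(q/p)$-th powers of its elements generate an ideal of $\cA_q$ of rank $\ge(q/p)^n$, with slopes $\ge(q/p)\mu^-(\mathcal H)-o(q)$. The quotient has slopes $\ge-o(q)$. This contradicts $\deg\cA_q=0$ for large $q$. So $\cA_p=\cO\oplus I$ is $\gamma$-flat, and so is its quotient $I/I^2=\Omega_F$ of degree zero.
\end{proof}

\subsection{The base of the nef reduction}

\begin{thm}\label{thm:flat}
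Let $F\subset k(X)$ be the nef reduction of $L$. Then $\Omega_F$ is $\gamma$-flat for every admissible $\gamma$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:descent}, there are an adapted $\Q$-factorial model $Y$ of $F$ and a Cartier divisor $M$ on it, of maximal nef dimension, numerically equivalent to a positive integral multiple of $L$. Write $f\colon X\dashrightarrow Y$. Its generic fiber $X_\xi$ is regular and projective, and $\Theta=f^*M-K_X$ is nef on the graph. By Proposition~\ref{prop:frob}, it is enough to prove $f^*K_Y\cdot\gamma\le0$.

\emph{Step 1.} Let $\beta\le A\cdot\gamma$ be the supremum of $f^*G\cdot\gamma$ over the $\Q$-divisors $G$ on $Y$ such that $A-f^*G$ is $\Q$-linearly effective. The rule $tA+f^*G\mapsto t\beta+f^*G\cdot\gamma$ is nonnegative on big classes. So it defines a linear form on $\R A+f^*N^1(Y)$, which extends to a form on $N^1(X)$ nonnegative on effective classes. The extension is admissible and agrees with $\gamma$ on $f^*K_Y$. We may thus assume $A\cdot\gamma=\beta$.

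\emph{Step 2.} Let $\cE_{b,i}$ be the direct image of $\cO(bA+i\Theta)$ from the open set where $f$ is a morphism to the smooth locus of $Y$. Its generic stalk is $H^0(X_\xi,bA+i\Theta)$. We define its $\mu^-$ as the supremum over coherent subsheaves of full rank, and put $\alpha(b)=\inf_{i\ge0}\mu^-(\cE_{b,i})\le b\beta$. Fujita vanishing on the graph and on $X_\xi$ shows that $\alpha$ is finite and superadditive for large arguments. We claim that $\alpha(b)/b\to\beta$.

Take $0\ne u\in H^0(mA-f^*G)$ with $\deg G>m(\beta-\eta)$. Replacing $u$ by powers, we find arbitrarily large $q$, with $m/q$ bounded below, such that $u$ has multiplicity $<q$ everywhere. The trace map composed with multiplication by $u$ is then surjective. For $b$ large and all $i$, Fujita vanishing on $X_\xi$ gives generic surjections
\[
\Fr^e_*\bigl(\cE_{qb-m,\,qi+q-1}(G-(q-1)M)\bigr)\longrightarrow\cE_{b,i}.
\]
Pull back by $\Fr^e$. For $q$ large, Proposition~\ref{prop:frob}(1) yields
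\[
q\alpha(b)\ge\alpha(qb-m)+m(\beta-2\eta)\ge(q-1)\alpha(b)+\alpha(b-m)+m(\beta-2\eta).
\]
So $\alpha(b)-\alpha(b-m)\ge m(\beta-2\eta)$ for all large $b$, which proves the claim.

\emph{Step 3.} Fix a large $b$ and put $B=bA$. Over the perfect closure of $k(X)$, let $\widehat\cO_Y\subset\widehat\cO_X$ be the completed local rings at the tautological points. Let $\cP^s$ be the bundle of jets of order $<s$ on $X$, and let $\cM_s\subset\cP^s(B)$ be the image of $\cM=\widehat\cO_Y\otimes_FH^0(X_\xi,B)$.

Iterating the trace map gives generic surjections $\Fr^e_*(\cE_{qb,q-1}((1-q)M))\to\cE_{b,0}$ for all $e$. Hence, for a power $q_0\ge s$ of $p$, the bundle $\Fr^{e*}\cM_s$ is generically a quotient of $\cA_{qq_0}(\cE_{qb,q-1}((1-q)M))$. Letting $q\to\infty$, we get $\mu^-(\cM_s)\ge b\beta=\deg B$.

Now $\cM_2=\cP^2(B)$, and $\cP^2(B)\otimes B^{-1}$ is an extension of $\cO$ by $\Omega_X$ of degree $K_X\cdot\gamma\le0$. Therefore $\Omega_X$ is $\gamma$-flat. It follows that all $\cP^s$, $\cP^s(B)\otimes B^{-1}$ and $\cM_s\otimes B^{-1}$ are $\gamma$-flat.

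\emph{Step 4.} The scheme $X_\xi\times_F\operatorname{Spec}\widehat\cO_Y$ is irreducible and Cohen--Macaulay, so $\cM=\varprojlim\cM_s$. Since $\cM$ generates $B$, an element $g\in\widehat\cO_X$ with $g\cM\subset\cM$ defines a global function on this scheme, and so lies in $\widehat\cO_Y$. Thus $\widehat\cO_Y$ is the inverse limit of the $\gamma$-flat bundles
\[
\ker\bigl(\cP^s\to\mathcal Hom(\cM_s,\cP^s(B)/\cM_s)\bigr).
\]
Its image in $\cP^s$ is a stable image of this system, hence $\gamma$-flat. If $\mathfrak n$ is the maximal ideal of that image, then $\mathfrak n/\mathfrak n^2$ is $\gamma$-flat as well. For large $s$ the map $\Omega_F\to\mathfrak n/\mathfrak n^2$ is generically bijective, so $\deg\Omega_F\le0$.
\end{proof}

\section{Gauss maps and multiplicities}

\subsection{A differentiation lemma}
Let $V$ be a model of dimension $n$ over an algebraically closed field $k_0\supset k$, with function field $E$. Let $Q$ be a big semiample divisor of $E$ and $W_l=H^0(lQ)\subset E$; the integer $l$ is always sufficiently divisible. We view $E\otimes_{k_0}E$ as a ring of functions of two generic points $x,y$, and write $\ord$ for the order along the diagonal.

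Let $W_l(t)\subset E\otimes W_l$ be the subspace where $\ord\ge t$, and $\rho_l(t)$ its codimension. Let $\Pl_l(t)\subset E$ be the $k_0$-span of its Pl\"ucker coordinates, defined up to a common factor. The limit $\lambda(t)=\lim n!\rho_l(tl)/l^n\le t^n$ exists. For $t<\tau(Q)$, the volumes of the moving parts of $W_l(tl)$, divided by $l^n$, tend to $Q^n-\lambda(t)$ \cite[Theorem~3.5]{LM09}. As $\rho_l(t)$ increases with $l$, the function $\lambda(t)/t^n$ is nonincreasing.

\begin{defn}
We say that $Q$ has \emph{Gauss constant} $c\ge1$ if, for every $t>0$ and all sufficiently divisible $l$, we have $[\Pl_l(tl)]\preceq c\,l\,\rho_l(tl)\,Q$.
\end{defn}

In this subsection and the next, $Q$ has Gauss constant $c$.

\begin{lem}\label{lem:det}
Let $\mathfrak p$ be a prime of $E\otimes E$ and $0<2e\le t$. Suppose some element $s\in W_l(tl)$ has order $\le(t-2e)l$ at $\mathfrak p$ in the variable $y$. Then there are $m$ and $\Delta\in W_m\otimes W_m$ with
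\[
\Delta\notin\mathfrak p,\qquad\ord\Delta\ge\frac{e^{n+1}}{5c\,t^n}\,m .
\]
\end{lem}

\begin{proof}
Taking powers of $s$, we let $l$ grow. Put $\rho=\rho_l(el)$. Let $a(x)$ and $b(y)$ be Pl\"ucker vectors in $\bigwedge W_{2l}^\vee$ of the spaces of derivatives of order $<tl$ at $x$ and of order $<(t-e)l$ at $y$. At $\mathfrak p$, the first space kills $sW_l$, while the second has rank $\ge\rho$ on it. Contractions of $b$ with constant multivectors span the $\rho$-th exterior power of the second space. So, for one such contraction $b'$, some coordinate $\Delta$ of $a(x)\wedge b'(y)$ is not in $\mathfrak p$.

By Taylor's formula, $\ord\Delta\ge\rho(el-1)$. Also $\Delta\in\Pl_{2l}(tl)\otimes\Pl_{2l}((t-e)l)$. By the monotonicity of $\lambda(t)/t^n$, both Pl\"ucker divisors are $\preceq3cl(t/e)^n\rho\,Q$. It remains to replace $\Delta$ by a power and multiply it by suitable nonzero functions of $x$ and of $y$.
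\end{proof}

Let $\bB(t)\subset\operatorname{Spec}(E\otimes E)$ be the common zero locus of all $W_l(tl)$.

\begin{lem}\label{lem:diff}
For $0<\eta\le1/2$ there is $\Lambda_\eta=\Lambda(n,c,\eta)$ with the following property. If $\mathfrak p\in\bB(t_0)$ and $t\ge\Lambda_\eta t_0$, then all Hasse derivatives in $(x,y)$ of order $<(1-\eta)tl$ of all elements of $W_l(tl)$ lie in $\mathfrak p$.
\end{lem}

\begin{proof}
Put $\Lambda=5c(2/\eta)^{n+1}$, and let $\mathfrak p'$ be the transpose of $\mathfrak p$. Every $\Delta\in W_m\otimes W_m$ of order $\ge t_0m$ lies in $\mathfrak p'$, since its transpose lies in $W_m(t_0m)$. By Lemma~\ref{lem:det} with $e=\eta t/2$, for $t\ge\Lambda t_0$ the elements of $W_l(tl)$ have order $>(1-\eta)tl$ in $y$ at $\mathfrak p'$. In particular $\mathfrak p'\in\bB(\Lambda t_0)$. Repeating the argument gives the same bound at $\mathfrak p$ for $t\ge\Lambda^2t_0$. Finally, $\partial_x^\alpha$ maps $W_l(tl)$ into $W_l(tl-|\alpha|)$, so we can take $\Lambda_\eta=\Lambda^2/\eta$.
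\end{proof}

We use B\'ezout's inequality in the following form (compare \cite{Dem93}). Consider a subsystem of $|lQ|$ with moving part $lQ'$. Let $R$ be a $d$-dimensional component of its base locus, meeting the smooth locus of the model, along which all members have multiplicity $\ge tl$. Then, for nef $N_i$,
\begin{equation}\label{eq:bez}
t^{n-d}R\cdot N_1\cdots N_d\le(Q^{n-d}-Q'^{\,n-d})\cdot N_1\cdots N_d .
\end{equation}
In particular, let $R\subset V_E$ be a common component of $\bB(t_0)$ and $\bB(t)$, where $\Lambda_{1/2}t_0\le t<\tau(Q)$. Taking $N_i=Q$ and using Lemma~\ref{lem:diff}, we obtain
\begin{equation}\label{eq:loss}
(t/2)^{n-d}\,Q^d\cdot R\le\lambda(t)\le\min\{t^n,Q^n\}.
\end{equation}

\subsection{Gaps and fibrations}

\begin{prop}\label{prop:gap}
Let $x$ be a geometric generic point of $V$.
\begin{enumerate}
\item There are $t\ge\tau(Q)/C(n,c)$, a subvariety $\Sigma\ni x$ of some codimension $e$ with $t^eQ^{n-e}\cdot\Sigma\le Q^n$, and a nonzero section of some $lQ$ with multiplicity $\ge tl$ along $\Sigma$.
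\item For every $\Xi>0$ there is $\delta=\delta(n,c,\Xi)>0$ such that the following holds. If $\eps(Q)\le\delta\tau(Q)$, there are a separable fibration $f\colon V\dashrightarrow T$ with $0<\dim T<n$, with fiber $V'\ni x$, and a number $t$ with
\[
\Xi\,\tau(Q|_{V'})\le t\le\tau(Q),
\]
such that $V'$ is a component of the base locus of the sections of some $lQ$ with multiplicity $\ge tl$ along $V'$. The fibration is preserved by all semilinear automorphisms that preserve $Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Given $t_0<\dots<t_n<\tau(Q)$, there is $i$ such that $\bB(t_i)$ and $\bB(t_{i+1})$ have a common component $R$ through $x$, because their dimensions at $x$ are less than $n$. For (1), take a geometric progression of ratio $\Lambda_{1/2}$ ending at $\tau(Q)/2$, and apply \eqref{eq:loss}.

For (2), put $\eps=\eps(Q)$ and $t_0=2\eps$. Choose each $t_{i+1}/\eps$ sufficiently large in terms of $t_i/\eps,n,c,\Xi$. This is possible if $\delta$ is small. Then $d=\dim R>0$.

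\emph{The fibration.} Let $V'\ni x$ be a geometric component of $R$, and $y$ a generic point of $V'$. By Lemma~\ref{lem:diff}, the elements of $W_l(t_{i+1}l)$ have order $\ge t_il$ at $y$. So they vanish on every component $V''\ni y$ of the locus $\bB(t_i)$ attached to $y$. The closure of $V''$ over $\overline E$ contains $V'$ and lies in $\bB(t_{i+1})$, hence equals $V'$. Thus the locus $\bB(t_i)$ attached to a generic point has a unique geometric component through that point, and this component is the same for $x$ and $y$. Its Chow point defines a fibration $E_1=k_0(T)\subset E$ with fiber $V'$, which has the required invariance.

\emph{Bounds.} Write $R=qV'$ as a geometric cycle; $q$ is a power of $p$. By \eqref{eq:loss} at $\Lambda_{1/2}t_i$, we have $qQ^d\cdot V'\le c_1\eps^d$, where $c_1$ depends only on $t_i/\eps,n,c$. By \eqref{eq:sesh}, it follows that $q\le c_1$ and $\tau(Q|_{V'})\le c_1\eps$.

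Let $q_0$ be the multiplicity of $V'$ in the scheme-theoretic geometric fiber. Choose $z_1,\dots,z_d\in E$ making $V'\dashrightarrow\mathbb A^d$ generically \'etale, and write $E_x$ for the copy of $E$ in the variable $x$. Then $q$ is the inseparable degree of $E_x(R)/E_x(z)$, and $q_0$ is that of $E/E_1(z)$. As $E_1(z)$ is algebraically closed in $E_x(z)$, minimal polynomials over the former stay irreducible over the latter. So the elements of $E^q$ are separable over $E_1(z)$, and $q_0\le q^n\le c_1^n$.

\emph{Separability.} Suppose that $E/E_1$ is inseparable. By Lemma~\ref{lem:sep}, the kernel of $f^*\Omega_T\to\Omega_V$ varies along $V'$. So the maximal ideal $\mathfrak m$ of $T_{\overline E}$ at $f(x)$ contains a function $g$ of order $1$ along $V'$ and of order $\ge2$ at $x$. For $0\le s\le1$, let $v_s$ be the monomial valuation at $x$ with weight $1$ on coordinates defining $V'$ and weight $s$ on the remaining ones. Then $v_s(g)$ takes every value in $[1,2]$.

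Choose an integer $m>12^nc_1^n$, put $\eta=1/(4m(m+1)^2)$, and let $t'=t_{i+1}$. Let $S$ be a complement of $W_l(t'l)$ in $\overline E\otimes W_l$. Since $\eta t'\ge\Lambda_\eta t_i$, Lemma~\ref{lem:diff} shows that on $S\setminus\{0\}$ we have $v_1<t'l$ and $v_1-v_0\le\eta t'l$. Put $b=\lfloor t'l/m\rfloor$ and consider $\sum_{j=0}^mg^{jb}s_j$, with $s_j\in S$ not all zero. Choose $\xi\in[1,2]$ at distance $\ge(m+1)^{-2}$ from all crossing points of the affine functions $jb\xi+v_0(s_j)$, and choose $s$ with $v_s(g)=\xi$. The nonzero terms of the sum then have distinct values under $v_s$, all less than $3t'l$.

Therefore $\bigoplus_jg^{jb}S$ injects into the quotient by $\mathfrak m^{\lceil3t'l\rceil}$ of the $\cO_{T_{\overline E},f(x)}$-module generated by $W_l$. This module has at most $q_0(Q^d\cdot V')l^d/d!+o(l^d)$ generators. Comparing dimensions by means of \eqref{eq:loss}, we get $m+1\le\binom nd6^{n-d}q_0$, a contradiction. So $f$ is separable, and (2) holds with $t=t_{i+1}/2$.
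\end{proof}

\subsection{Doubling}\label{ss:double}
Now let $d=\dim V$. Fix $u\in E^*$ and positive integers $J,m_0$ prime to $p$, and put $j=Jm_0$. For $\sigma\in\{\pm1\}^b$, consider $V^b\times\Gm$, with projections $p_\iota$ to $V$ and coordinate $w$ on $\Gm$. Set
\[
Q_b=\sum_\iota p_\iota^*Q,\qquad u_\sigma=\prod_\iota p_\iota^*u^{\sigma_\iota},\qquad Q_\sigma=Q_b+\tfrac1{m_0}[\langle1,u_\sigma w^j\rangle].
\]
Then $H^0(lQ_\sigma)$ is spanned by the elements
\begin{equation}\label{eq:weights}
\varphi w^i\quad\text{with}\quad0\le i\le lJ,\quad\varphi^ju_\sigma^{-i}\in H^0(jlQ_b).
\end{equation}
We call $i$ the weight. Moreover,
\begin{equation}\label{eq:Qsigma}
Q_\sigma^{bd+1}=(bd+1)J\,Q_b^{bd},\quad\eps(Q_\sigma)\ge\min\{J,\eps(Q)\},\quad\tau(Q_\sigma)\le J+b\tau(Q).
\end{equation}

\begin{prop}\label{prop:double}
Suppose that $1/c\le\eps(Q)\le\tau(Q)\le1$ and that $Q_\sigma$ has Gauss constant $c$. Then
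\[
\tau(Q_\sigma)\le C(b,d,c)\bigl(1+\tau(Q_{(\sigma,-\sigma)})\bigr).
\]
\end{prop}

\begin{proof}
Here $W_l$, $\rho_l$ and $\tau$ refer to $Q_\sigma$. Let $U_l\subset W_l\otimes W_l$ be the part of total weight $lJ$. Dividing by $(u_\sigma w^j)^{l/m_0}$ in the second variable identifies $U_l$ with $H^0(lQ_{(\sigma,-\sigma)})$, with coordinate $w_1/w_2$ on $\Gm$. Put $t=(1+\tau(Q_{(\sigma,-\sigma)}))l$.

Apply Lemma~\ref{lem:det} with $\mathfrak p=0$ and parameters $\tau/2,\tau/4$. Take a homogeneous component of the resulting element, raise it to the $j$-th power, and adjust its weight by powers of $u_\sigma w^j$ in the two variables. We obtain $0\ne\Delta\in U_m$ with $\ord\Delta\ge\tau m/C$.

Let $z=(x,w)$ be a geometric generic point. A generic complete intersection on the blow-up of $x$ gives a curve in $V^b$ whose $Q_b$-degree is at most $C$ times its multiplicity at $x$. Lift it to the locus where $u_\sigma w^j$ takes the same value as at $z$, and let $\Gamma$ be the normalization of a component. Let $\mathfrak e$ be the divisor of $\Gamma$ defined by $\mathfrak m_x$. Then $Q_\sigma\cdot\Gamma\le C\deg\mathfrak e$. Each point of $\mathfrak e$ maps to a translate $\zeta z$ with $\zeta^j=1$, and there $\mathfrak m_{\zeta z}$ generates $\cO(-\mathfrak e)$.

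Let $\cJ_l^t$ be the quotient bundle of $W_l\otimes\cO_\Gamma$ given by the Gauss map of $W_l(t)$. Let $\mathcal H\subset\cJ_l^{2t}$ be the Harder--Narasimhan part of slopes $>\beta$, where $\beta=2^{bd+3}cl\,Q_\sigma\cdot\Gamma$. Suppose $\mathcal H\to\cJ_l^t$ is nonzero. Then $\mathcal H\cdot W_l\subset\cJ_{2l}^{2t}$ has rank $\ge\rho_l(t)$ and slope $>\beta$. Since $\cJ_{2l}^{2t}$ is nef, this gives
\[
\beta\rho_l(t)<\deg\cJ^{2t}_{2l}\le2cl\,\rho_{2l}(2t)\,Q_\sigma\cdot\Gamma ,
\]
which is false for large $l$. So $\cJ_l^t$ is a quotient of $\cJ'=\cJ_l^{2t}/\mathcal H$, whose slopes are at most $\beta$.

Let $\cJ(z)$ be the space of jets of order $<t$ at $z$. By the choice of $t$ and by $\Gm$-invariance, the map $U_l\otimes\cO_\Gamma\to\cJ(z)\otimes\cJ'$ is injective. The saturation of its image has degree $\le\beta\dim U_l$. On the other hand, consider a point of $\mathfrak e$ over $\zeta z$. The translate of $\Delta^{l/2m}U_{l/2}$ by $\zeta$ in the second variable has dimension $\ge\dim U_l/C$. Its image vanishes there to order at least $(\tau l/C-3t)$ times the multiplicity of $\mathfrak e$. Hence $(\tau l/C-3t)\deg\mathfrak e\le C\beta$, which is the assertion.
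\end{proof}

\section{Flat pairs}\label{sec:flat}

\subsection{Choice of a fibration}

\begin{defn}
A \emph{flat pair} $(F,M)$ consists of a fibration $F\subset k(X)$ such that $\Omega_F$ is $\gamma$-flat for all admissible $\gamma$, and an average $M$ of $L$ on $F$ that is dominated by $L$.

The field $k$ is \emph{transverse}. Inductively, a fibration $F_0\subset k(X)$ is \emph{transverse} if, for some transverse $F'\subset F_0$, the fiber of $F_0/F'$ has a nef divisor of maximal nef dimension that is dominated by $L$ on the fiber of $k(X)/F'$.
\end{defn}

\begin{lem}\label{lem:trans}
Let $F_0$ be transverse, and let $X_0$ be the fiber of $X$ over $F_0$.
\begin{enumerate}
\item Let $G$ be a prime divisor of $X_0$ whose image in $X$ has codimension $\ge2$. Then there is $c$ such that $cL+\eta A-G$ is $\Q$-linearly effective for all $\eta>0$.
\item Every average of $L$ on $F_0$ has maximal nef dimension.
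\end{enumerate}
\end{lem}

\begin{proof}
Let $F'$ be as in the definition. Let $X'\dashrightarrow T'$ be the induced map of fibers over $F'$, and $M'\preceq cL$ the nef divisor on $T'$. We argue by induction.

(1) The divisor $G$ lies over a horizontal prime divisor $G'$ of the normalized graph of $X'\dashrightarrow T'$. If $G'$ is a divisor on $X'$, we use the induction hypothesis. Otherwise $G'$ is covered by curves that are contracted in $X'$ and map onto generic curves of $T'$. The big divisor $cL+\eta A-M'$ has a fixed negative degree on them. Computing on a smooth alteration, we see that its effective members contain $G'$ with coefficient bounded below independently of $\eta$.

(2) An average $M_0$ of $L$ dominates $M'$ on $T'$. So it is positive on generic curves contracted over $F'$. In the same way it dominates the nef divisors of the earlier steps, on the corresponding fibers, and so is positive on all generic curves.
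\end{proof}

For the rest of this section, let $(F,M)$ be a flat pair with $M$ not big. Choose a transverse $F_0\subset F$ of maximal transcendence degree such that $M$ is not big on the fiber of $F/F_0$. Let $Y$ be a $\Q$-factorial model of $F$, adapted to $X$, on which $M$ is defined and which maps to a model of $F_0$. Let $V$ be its fiber, $d=\dim V>0$, $k_0=\overline{F_0}$ and $E=k_0(V)$.

The divisor $L$ is not big on the fiber $X_0$ of $X$, since its average is not big on $V$. Let $\nu$ be its numerical dimension there. Define an integer-valued degree on $X_0$, the \emph{height}, by
\[
h(D)=D\cdot L^\nu\cdot A^{\dim X_0-\nu-1}.
\]
By Lemma~\ref{lem:trans}(1), prime divisors of positive height lie over prime divisors of $X$, and hence over points of codimension $\le1$ of $V$. For a nef divisor $B$ of $E$, apply \eqref{eq:siu} on $X_0$ with $Q=sL+A$, and then average. This gives
\begin{equation}\label{eq:dom}
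B\preceq\bigl(Ch(B)+O(1/s)\bigr)(sM+A)\qquad(s\to\infty),
\end{equation}
with $C$ independent of $B$. In particular, if $h(B)=0$, then $B$ is dominated by $L$ on $X_0$ and by $M$ on $V$. So an ample divisor on $V$ has positive height.

\begin{prop}\label{prop:fiber}
The extension $F/F_0$ is separable, and $\Omega_V$ is $h$-flat, also after any algebraically closed extension of $k_0$. Only finitely many prime divisors of $V$ have height zero.
\end{prop}

\begin{proof}
Suppose $g\in E\setminus k_0$ has polar divisor of height zero. Replacing it by a power of a symmetric function of its conjugates, we may assume $g\in F$. By \eqref{eq:dom}, the algebraic closure of $F_0(g)$ in $F$ is transverse. Also $M$ is not big on the new fiber, for otherwise $M+[\langle1,g\rangle]$ would be big on $V$. This contradicts maximality. Consequently, consider a map, defined over $E$, from a trivial bundle to an $h$-flat bundle. Its image has height zero, so the image is saturated and the kernel is defined over $k_0$.

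On $X$, the height is given by an admissible class. Harder--Narasimhan filtrations over an extension $k_1$ of $k_0$ are invariant under $\operatorname{Aut}(k_1/F_0)$, and so descend to the perfect closure of $k(X)$. Hence $\Omega_F$ is $h$-flat over $k_1$. Apply the previous paragraph to $\Omega_{F_0}\otimes\cO\to\Omega_F$. By Lemma~\ref{lem:sep}, this map is injective. It is saturated at all divisors of positive height, so its cokernel there is $\Omega_V$, which is therefore $h$-flat.

The last assertion is a variant of Jouanolou's argument. The group $\mathrm{Cl}(V)/p$ is finite. So infinitely many prime divisors of height zero would give $d+1$ logarithmic forms $dg_i/g_i$ with poles only on such divisors and with independent residues. These forms are independent over $k_0$, hence over $E$ by the first paragraph. This is absurd.
\end{proof}

\subsection{Polarizations of maximal volume}
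Let $\mathcal V(Y)\subset N^1(Y)_\R$ be the span of the \emph{rational} classes $D$ such that $M$ dominates both $D$ and $-D$. Let $\Phi(Y)$ be the cone of pseudo-effective classes in $\mathcal V(Y)$. Fix Cartier divisors $D_i$ whose classes form a basis of $\mathcal V(Y)$. They have height zero.

Fix a separating transcendence basis of $F/F_0$. Choose $A$ effective on $Y$, with support containing the $D_i$ and the images of all prime divisors of $Y$ or $V$ with $c_G\neq0$ in \eqref{eq:eis}. For an $\R$-divisor $P$ supported on $A$, put $U(P)=k_0\cdot H^0(Y,P)\subset E$. Then
\begin{equation}\label{eq:der}
\partial^\alpha U(P)\subset U(P+C|\alpha|A).
\end{equation}
From here on, $C$ denotes positive constants that depend only on the data fixed so far and on the number $b$ of factors.

Let $r\ge1$ and $0<\kappa\le r$, and let $P$ be supported on $A$, with $P-rA$ pseudo-effective. Let $\cS=\cS(P,\kappa)$ be the convex set of nef divisors $B$ of $E$ such that
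\[
h(B)\le\kappa,\qquad mB\preceq[U(mP)]\ \text{ for some }m>0 .
\]
It contains $(rM+\kappa A)/C$. Take an element whose volume is at least half the supremum of the volumes in $\cS$, and replace it by the mean of its conjugates over $F_0$. Let $Q\in\cS$ be the mean of this element, of $(rM+\kappa A)/C$, and of a small invariant ample divisor on a model carrying both. For $B\in\cS$ we have $(B+Q)/2\in\cS$, and hence $(B+Q)^d\le CQ^d$. Thus
\begin{equation}\label{eq:john}
B\cdot Q^{d-1}\le CQ^d,\qquad B\preceq CQ\qquad(B\in\cS).
\end{equation}
By specialization, the first inequality also holds for $B=[U]/m$, whenever $U\subset k_1\cdot U(mP)$ is a subspace over an extension $k_1$ with $h([U])\le m\kappa$.

We shall use the construction of \S\ref{ss:double} with the following data:
\begin{itemize}
\item[$(*)$] an integral combination $N$ of the $D_i$ such that $P\pm JN$ are big and $M+JN$ is pseudo-effective, and $u=u_1/u_0$, where $u_0$ and $u_1$ are nonzero sections on $Y$ of $m_0(M'+\kappa'A)$ and $m_0(M'+\kappa'A+JN)$.
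\end{itemize}
Here $M'$ is a fixed Cartier multiple of $M$, the number $0<\kappa'\le1$ satisfies $\kappa'h(A)\le\kappa$, and $m_0$ is large and prime to $p$. If $H_0,H_1$ are the zero divisors of $u_0,u_1$, then $\Div u=H_1-H_0-jN$. Put $N_\sigma=\sum\sigma_\iota p_\iota^*N$.

\begin{prop}\label{prop:gauss}
The divisor $Q$ has Gauss constant $C(1+\tau(Q)/r)$. Under $(*)$, the divisor $Q_\sigma$ has Gauss constant $C(1+\tau(Q_\sigma)/r)$.
\end{prop}

\begin{proof}
We treat $Q_\sigma$; for $Q$, take $b=1$ and omit $w$. Say that a finite-dimensional space $U=\bigoplus_{0\le i\le mJ}U_iw^i\subset k_0(V^b)[w]$ has \emph{size} $\le m$ if
\begin{enumerate}[(a)]
\item there is $g\neq0$ with $gU_i\subset\bigotimes_\iota U(mP+\sigma_\iota iN)$ for all $i$;
\item there is a divisor $\mathcal D$ on $V^b$, of height $\le m\kappa$ on the generic slice in each of the $b$ directions, with $U_i\subset H^0(\mathcal D+iN_\sigma)$ for all $i$.
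\end{enumerate}
Sizes are subadditive under products, and every such graded space has finite size. The section ring of $[U]$ is finite over the algebra generated by $U$, so $H^0(l[U])$ has size $\le lm+O(1)$. As $Q\in\cS$, it follows that $H^0(lQ_b)$ has size $\le Cl$ for large $l$. By $(*)$, the pencil $\langle1,u_\sigma w^j\rangle$ has size $\le Cm_0$. Hence $W_l=H^0(lQ_\sigma)$ has size $\le Cl$.

We may assume $t\le\tau(Q_\sigma)$. Put $\rho=\rho_l(tl)$ and $c=1+\tau(Q_\sigma)/r$. We claim that $\Pl_l(tl)$ has size $\le Cc\rho l$. Its generators can be taken to be the $\rho\times\rho$ minors, on fixed rows, of the matrix of derivatives of $gW_l$, where we use the operators $w^a\partial_w^{a}$ in the variable $w$. They are homogeneous, and \eqref{eq:der} gives (a).

For (b), regard $W_l$ as a space of sections on the $\Gm$-torsor of $N_\sigma$ over the smooth locus of $V^b$. The sheaf of jets of $\cO(\mathcal D)$ on this torsor descends to a bundle $\cP$, filtered by bundles $\operatorname{Sym}^a\Omega_{V^b}\otimes\cO(\mathcal D)$. An element of weight $i$ gives a section of $\cP(iN_\sigma)$. Let $\cJ\subset\cP$ be the saturated subsheaf spanned by these sections. The Pl\"ucker coordinates of weight $i$ are sections of $\det\cJ\otimes\cO(iN_\sigma)$. By Proposition~\ref{prop:fiber}, on each slice $h(\det\cJ)\le\rho\,h(\mathcal D)$. This proves the claim.

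Now let $U$ have size $\le m$. Since $h(N)=0$ and $P\pm JN$ are big, \eqref{eq:john} applies to $[U_i]/2m$ on each generic slice. So $[U_i]\cdot Q_b^{bd-1}\le CmQ_b^{bd}$, and $[U_i]\preceq CmQ_b$. The dimension of a birational linear system is at most its volume plus the dimension of the variety. Multiplying $U_i$ by a fixed birational system, we get
\[
\dim U\le Cm^{bd+1}J\,Q_b^{bd}\qquad(m\gg0).
\]
Apply this to the powers of $\Pl_l(tl)\cdot W_{m'}$, where $m'=\lceil c\rceil\rho l$. It follows that $([\Pl_l(tl)]+m'Q_\sigma)^{bd+1}\le C(m'Q_\sigma)^{bd+1}$. By \eqref{eq:siu}, $[\Pl_l(tl)]\preceq Cm'Q_\sigma$.
\end{proof}

\begin{prop}\label{prop:iso}
If $\tau(Q)\le r\max\{1,\tau(A|_V)\}$, then $\tau(Q)\le C\eps(Q)$. Moreover, $\tau((M+\eta A)|_V)\to0$ as $\eta\to0$.
\end{prop}

\begin{proof}
The Gauss constant of $Q$ is bounded. If $\eps(Q)/\tau(Q)$ is very small, Proposition~\ref{prop:gap}(2) gives $f\colon V\dashrightarrow T$, $V'$ and $t$, with $\Xi$ as large as we like. Take $T$ adapted to $V$. Put $d'=\dim V'$, $e=\dim T$ and $\tau'=\tau(Q|_{V'})$. Since $CQ-rM-\kappa A$ is nef,
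\[
\kappa\le C\tau'\le Ct/\Xi,\qquad r(M^{d'}\cdot V')^{1/d'}\le C\tau'\le Cr/\Xi .
\]
By integrality, $M$ is not big on $V'$.

Let $\Gamma\subset T$ be a curve through $f(x)$. Some section of $lQ$ with multiplicity $\ge tl$ along $V'$ is nonzero on the family over $\Gamma$. So $f_*(Q^{d'+1})\cdot\Gamma\ge t(Q^{d'}\cdot V')\mult_{f(x)}\Gamma$, that is, $\eps(Q_T)\ge t/(d'+1)$. Put $\theta=-h(K_T)$. This is a nonnegative integer, since $\Omega_T\subset\Omega_V$. The determinants of the jet bundles of $lQ_T$ give $\theta\le(e+1)h(Q_T)/\eps(Q_T)$.

In the notation of Lemma~\ref{lem:wr}, we have $\mu^-(\Omega_f)\ge0$ and $h(\Omega_f)+h(R)=\theta$. So $\mu^+(\Omega_f(2R))\le2\theta$, and that lemma yields
\[
\theta\le C(\kappa+2\tau'\theta)/t\le C(1+\theta)/\Xi .
\]
Hence $\theta=0$. Now Lemma~\ref{lem:wr} for $M+\eta A$, together with \eqref{eq:limit}, shows that $M_1=\phi_M(M)$ has height zero.

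We claim that $M_1\not\equiv0$. Otherwise, let $\nu'$ be the numerical dimension of $M$ on $V'$. On generic complete intersections of class $(M+\eta A)^{\nu'}A^{d'-\nu'}$, an ample divisor of $T$ dominates $A$, uniformly in $\eta$, by \eqref{eq:siu}. Letting $\eta\to0$, we find that $M^{\nu'+1}A^{d-\nu'-1}=0$ on $V$. By \eqref{eq:bez} and \eqref{eq:dom},
\[
t^e\,V'\cdot M^{\nu'}A^{d'-\nu'}\le Q^eM^{\nu'}A^{d'-\nu'}\le C\kappa^e .
\]
The left side is at least $t^e/C$. This contradicts $\kappa\le Ct/\Xi$.

So the nef reduction of $M_1$ has a base of positive dimension. This base carries a nef divisor of maximal nef dimension and height zero. The construction is Galois invariant, so up to a purely inseparable extension it comes from a field strictly between $F_0$ and $F$. That field is transverse. Its fiber contains $V'$, so $M$ is not big on it. This contradicts the choice of $F_0$ and proves the first assertion.

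For the second, take $P=A$ and $r=1$. By \eqref{eq:siu}, $(Q^d)A\preceq CQ$. Taking heights gives $Q^d\le C\kappa$. So $\tau(Q)\le C\eps(Q)\to0$ as $\kappa\to0$, while $M+\kappa A\preceq CQ$.
\end{proof}

\subsection{Finding a divisor}

\begin{prop}\label{prop:key}
If $D\in\Phi(Y)$ dominates no prime divisor of $Y$, then $D|_V\equiv0$.
\end{prop}

\begin{proof}
\emph{Step 1: parameters.} Fix a power of two $b\ge2d+4$. We shall fix a large $J$ prime to $p$; put $r=J$. Write $D=\sum c_iD_i$. By Dirichlet's theorem, there are arbitrarily large integers $a$ and integral combinations $N$ of the $D_i$ such that $\pm J(N-aD)$ is $\preceq M$ and $\preceq A$. Put $P=JaD+rA$.

The supremum of $\tau$ on $\cS(P,\kappa)$ is at least $\kappa/C$, and at most doubles when $\kappa$ doubles. It tends to zero with $\kappa$, by the last part of the previous proof, since $\cS(P,\kappa)\subset s\,\cS(A,\kappa)$ for a fixed large $s$. Choose $\kappa$ so that this supremum lies in $[1/2,1]$. By \eqref{eq:john} and Proposition~\ref{prop:iso},
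\[
\kappa\le C,\qquad1/C\le\eps(Q)\le\tau(Q)\le1 .
\]
Choose $u$ as in $(*)$. By \eqref{eq:Qsigma} and Proposition~\ref{prop:gauss}, all $Q_\sigma$ with at most $b$ factors have Gauss constant $C$. We stress that $C$ depends neither on $J$ nor on $a$.

\emph{Step 2: a curve of high multiplicity.} For $\sigma=(1)$ we have $\tau(Q_\sigma)\ge J^{1/(d+1)}/C$, by \eqref{eq:sesh} and \eqref{eq:Qsigma}. For large $J$, Proposition~\ref{prop:double} gives the same bound for some $\sigma\in\{\pm1\}^b$ with $b/2$ positive entries. By Proposition~\ref{prop:gap}(1), a nonzero section $s$ of $lQ_\sigma$ has multiplicity $\ge tl$ along a subvariety $\Sigma$ through the generic point $(x_1,\dots,x_b,w)$, where
\[
t\ge J^{1/(d+1)}/C,\qquad t^{\operatorname{codim}\Sigma}\le CJ .
\]
Hence $\operatorname{codim}\Sigma\le d+1$ for large $J$.

Let $\Gamma_0\subset V$ be a generic complete intersection curve of fixed large degree. Each of its points lies over a point of codimension $\le1$ of $V$. We may realize the $x_\iota$ with $\sigma_\iota=1$ as points of $\Gamma_0$. Let these $b/2$ coordinates vary in $\Gamma_0$, let $w$ vary, and fix the other $x_\iota$. The resulting subvariety meets $\Sigma$ in dimension $\ge b/2-d\ge2$. So the intersection contains a curve that is not a $\Gm$-orbit. Let $\Gamma$ be its smooth projective model.

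\emph{Step 3: coefficients.} Let $G_*$ be the sum of the prime divisors of $V$ of height zero. Let $\omega$ be the supremum of $1/m$ times the vanishing order, as a section of $mP$, of a nonzero element of $U(mP)$ along a component of $G_*$. We claim that $\omega=o(a)$ for fixed $J$.

Suppose $g\in U(mP)$ vanishes to order $me$ along a component lying over the prime divisor $G\subset Y$. The subspace $g^nU(nmP)$ fills a proportion $\ge1/C$ of $U(2nmP)$. Take a basis of the latter space inside $H^0(Y,2nmP)$. By \eqref{eq:eis}, its Wronskian shows that
\[
P+C\tau(P|_V)A\succeq(e/C)\,G .
\]
Since $M$ dominates $D$, Proposition~\ref{prop:iso} gives $\tau(P|_V)=o(a)$. There are finitely many such $G$, and $D$ dominates none of them. This proves the claim.

For $n$ large and divisible, let $\Wr$ be the Wronskian of $H^0(nQ)$, put $\rho=h^0(nQ)$, and let $\mathcal W=Q+\Div(\Wr)/n\rho$, as a divisor on $V$. The divisors $\mathcal W+CA$, $H_0/m_0$ and $H_1/m_0$ are effective of height $\le C$. As $h$ is integer-valued, their coefficients outside $G_*$ are at most $C$. By condition (a) in the proof of Proposition~\ref{prop:gauss} and by \eqref{eq:der}, each of them is contained in $1/m$ times the zero divisor of an element of $U(CmP)$, for some $m$. So their coefficients along $G_*$ are at most $C\omega$.

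\emph{Step 4: a local estimate.} By \eqref{eq:weights}, we can write $s=\sum\varphi_iw^i$, where $\varphi_i$ is a section of $\mathcal D+iN_\sigma$ and $\mathcal D=lQ_b+\frac l{m_0}\sum p_\iota^*(H_0+H_1)$. The zero divisor of the top nonzero coefficient $\varphi$ is at most
\[
Z+\tfrac{2l}{m_0}\textstyle\sum p_\iota^*(H_0+H_1),
\]
where $jZ$ is the zero divisor of a section $\psi$ of $jlQ_b$.

Consider a point of $\Gamma$ with uniformizer $\pi$. Write $x(\pi)$ for the map to $V^b$ in local coordinates. Let $w'$ be a local equation of $N_\sigma$ divided by $w$, and let $o$ be its order at this point. The sum of the integers $o$ over $\Gamma$ is $N_\sigma\cdot\Gamma$. Suppose that $o>0$. Define a valuation $v$ by expanding functions at $x(\pi)+\xi$, with weight $1$ on $\pi$ and weight $o$ on each coordinate of $\xi$.

Up to a power of $w'$, the section $s$ is a polynomial in $w'$ with regular coefficients and constant term $\varphi$. It lies in the $\lceil tl\rceil$-th power of the ideal $(\xi,w'-w'(\pi))$. Setting $w'=0$ gives
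\begin{equation}\label{eq:lower}
v(\varphi)\ge t\,l\,o .
\end{equation}

For a prime divisor $G$ of $V$ over $k_0$, we have $v(p_\iota^*G)=\min\{o,\ord_\pi p_\iota^*G\}$. Put $e_*=\sum_\iota\ord_\pi p_\iota^*G_*$. By Step 3, the values of $v$ on the pullbacks of $\mathcal W$, $H_0/m_0$ and $H_1/m_0$ are at most $C(o+\omega e_*)$. By \eqref{eq:eis}, a derivative of order $m$ lowers $v$ by at most $Cmo$.

Now consider the $b$-fold tensor power of the Wronskian matrix of $H^0(nQ)$, after trivializing $nQ$ locally. Its determinant has valuation $n\rho^b\sum v(p_\iota^*\mathcal W)$. Its rows are derivatives of order $\le bn$. Its columns form a basis of $H^0(nQ_b)$, and we can take a proportion $\ge1/C$ of them in $\psi^{n/2jl}H^0(nQ_b/2)$. Therefore
\[
v(Z)\le Cl\Bigl(o+\sum_\iota v(p_\iota^*\mathcal W)\Bigr).
\]
With \eqref{eq:lower}, this gives $t\,o\le C(o+\omega e_*)$. Fix $J$ so large that $t\ge2C$. Then $o\le\omega e_*$ at every point of $\Gamma$.

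\emph{Step 5.} Sum over $\Gamma$. The coordinates with $\sigma_\iota=-1$ are constant, and the others map to $\Gamma_0$. Dividing by the sum of the degrees of these maps, we get $N\cdot\Gamma_0\le\omega\,G_*\cdot\Gamma_0=o(a)$. Hence $D\cdot\Gamma_0\le0$. As $D|_V$ is pseudo-effective, it is numerically trivial.
\end{proof}

\section{Proofs of the main results}

\begin{thm}\label{thm:cone}
Let $(F,M)$ be a flat pair or the pair $(k(X),L)$. Let $Y$ be a $\Q$-factorial model of $F$ on which $M$ is defined. Then $\Phi(Y)$ is the closure of the cone generated by the prime divisors that it contains.
\end{thm}

\begin{proof}
We first treat flat pairs, by induction on $\dim Y$. If $M$ is big, then $\Phi(Y)$ is the whole pseudo-effective cone and there is nothing to prove. Otherwise, since the assertion for a higher model implies it for $Y$, we may adopt the setting of Section~\ref{sec:flat}.

Put $M_0=\phi_M(M)$, a divisor of $F_0$. Apply Lemma~\ref{lem:wr} to $M+\eta A$, on a $\Q$-factorial model of $F$ carrying $M_0$, for all curve classes nonnegative on effective divisors. There $\mu^+(\Omega_f(2R))$ is bounded by the degree of a fixed ample divisor. By \eqref{eq:limit} and Proposition~\ref{prop:iso}, letting $\eta\to0$ shows that $M$ dominates $M_0$. By Lemma~\ref{lem:trans}(2), $M_0$ has maximal nef dimension. Since $\Omega_{F_0}\subset\Omega_F$, Proposition~\ref{prop:frob}(2) shows that $(F_0,M_0)$ is a flat pair.

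Let $D$ span an extremal ray of $\Phi(Y)$. If $D$ dominates a prime divisor, that divisor lies in $\Phi(Y)$ and spans the same ray. Otherwise $D$ is movable, and $D|_V\equiv0$ by Proposition~\ref{prop:key}. Choose $T$ and $Y'$ as in Lemma~\ref{lem:descent}, with $M_0$ defined on $T$. Subtract an effective exceptional divisor from the pullback of $D$ to obtain a movable class $D'$ on $Y'$. The subtracted components are dominated by $M$, so $D'\in\Phi(Y')$. The map $\phi_M$ is rational and preserves $\preceq$. So the trace $B$ of $\phi_M(D')$ lies in the cone $\Phi(T)$ of $(F_0,M_0)$.

By induction, $B$ is a limit of effective classes dominated by $M_0$. By Lemma~\ref{lem:descent}, the traces on $Y$ of their pullbacks converge to $D$. They are effective and dominated by $M$. This completes the induction.

For $(k(X),L)$, let $F_0$ be the nef reduction and $M_0\equiv L$ an average. Then $(F_0,M_0)$ is a flat pair by Theorem~\ref{thm:flat}. All classes of $\Phi(Y)$ are numerically trivial on the fiber, so the same descent applies.
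\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The class of $D$ is a rational point of the interior of $\Phi(X)$ in $\mathcal V(X)$. By Theorem~\ref{thm:cone} and convexity, it is a nonnegative combination of prime divisors, and the coefficients can be taken rational.
\end{proof}

The reduction to invariant sections in the next proof is analogous to that of M\"uller \cite{Mul23} over $\mathbb C$.

\begin{proof}[Proof of Theorem \ref{thm:anti}]
The Albanese morphism $a\colon X\to\Alb(X)$ is surjective \cite[Theorem~1.3]{EP23}. The proof of \cite[Theorem~4.1]{FZ26} produces a connected family of automorphisms of $X$, containing the identity, which induces a dense set of translations. So $\operatorname{Aut}^0(X)_{\rm red}\to\Alb(X)$ is surjective. The largest anti-affine subgroup $G$ also surjects, and it is semi-abelian because $p>0$ \cite[Proposition~2.2]{Bri09}. Let $S$ be its torus.

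The torus $S$ acts on $H^0(\omega_X^{-m}\otimes a^*\cP)$ for $\cP\in\operatorname{Pic}^0(\Alb X)$. Let $\Pi$ be the set of all $\chi/m$, where $\chi$ is a weight of one of these spaces with $m>0$. It is closed under rational convex combinations, and nonempty by Theorem~\ref{thm:main}. We claim that $0\in\Pi$.

Let $\Pi'$ be the convex hull of the weights of $\omega_X^{-1}$ at the fixed points of $S$. Every nontrivial cocharacter $\xi$ has a fixed component on which all its normal weights are positive. So $0$ lies in the interior of $\Pi'$.

Let $X_\xi\to\mathbb P^1$ be the $X$-bundle associated with $\xi$, with fiber class $V$. We choose the sign so that a section of weight $i$ of a linearized line bundle contributes $\cO(i)$ to the direct image. Put $L_c=-K_{X_\xi/\mathbb P^1}-cV$. Approximating $-K_X$ by ample linearized divisors, we see that $L_c$ is pseudo-effective for $c\le\max_{\Pi'}\xi$ and nef for $c\ll0$. For $c\ll0$ the divisor $L_c-K_{X_\xi}$ is nef as well. By the second assertion of Theorem~\ref{thm:main}, $L_c$ is numerically effective for every rational $c<\max_{\Pi'}\xi$. Since $\Alb(X_\xi)=\Alb(X)$, this means that $\sup_\Pi\xi\ge\max_{\Pi'}\xi$. The set $\Pi$ is bounded, so its closure contains $\Pi'$. The claim follows.

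Hence the sheaf $(a_*\omega_X^{-m})^S$ is nonzero for some $m>0$. It is equivariant under the abelian variety $G/S$. So it is a homogeneous vector bundle, and it becomes trivial after an isogeny. Such a bundle contains a torsion line bundle $\cP$. Then $H^0(\omega_X^{-m}\otimes a^*\cP^{-1})\ne0$, and a power of a nonzero section proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:min}]
Apply Theorem~\ref{thm:main} to $K_X$ in (1), and to the given nef divisor in (2). If $k=\overline{\mathbb F}_p$ or $\Alb(X)=0$, every numerically trivial line bundle is torsion.
\end{proof}

\end{document}
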